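\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}

\def\qed{\hfill \rule{4pt}{7pt}}
\def\pf{\noindent {\it Proof. }}
\def\df{{\rm def}}

\begin{document}

\title{Subdivisions of $K_5$ in graphs of minimum degree five}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
He, Wang and Yu proved the conjecture of Kelmans and Seymour that 5-connected nonplanar graphs contain a subdivision of $K_5$. We prove that the same holds for all 4-connected nonplanar graphs of minimum degree at least 5. We also prove Mader's conjecture that every graph of minimum degree at least 5 contains $K_4^-$ or a subdivision of $K_5$. The Kelmans-Seymour theorem is not used; combined with an earlier theorem of Ma and Yu, our argument gives a short new proof of it. As a consequence, a smallest counterexample to Haj\'os' 4-coloring conjecture must have a vertex of degree 4.
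\end{abstract}

\section{Introduction}

Graphs in this paper are finite and simple. A subdivision of a graph $K$ is called a $TK$, and $K_4^-$ is $K_4$ with one edge deleted. Planar graphs contain no $TK_5$, and a basic problem is to determine how close to planar a graph with no $TK_5$ must be. Mader \cite{Ma98} proved that $3n-5$ edges on $n\ge 3$ vertices force a $TK_5$. In particular, minimum degree 6 does so, while the icosahedron shows that minimum degree 5 does not. Kelmans and Seymour conjectured that among 5-connected graphs only the planar ones avoid $TK_5$. Ma and Yu \cite{MY10,MY13} proved this when the graph contains $K_4^-$, and Kawarabayashi, Ma and Yu \cite{KMY15} when it contains $K_{2,3}$. He, Wang and Yu settled the conjecture in four papers, starting with a study of special separations \cite{HWY1} and ending with \cite{HWY4}.

The Kelmans-Seymour theorem gives no information about a graph with a cut of size 4. This is the case that matters for Haj\'os' conjecture that graphs with no $TK_5$ are 4-colorable, since a smallest counterexample is 4-connected \cite{YZ06} but not 5-connected. (See \cite{XXYY} for work on its 4-separations, and \cite{G26} for recent progress.) Our main result allows such cuts.

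\begin{theo}\label{main}
Every $4$-connected nonplanar graph of minimum degree at least $5$ contains $TK_5$.
\end{theo}

Neither number can be lowered. The graph $K_{4,4}$ has no $TK_5$. Three icosahedra glued along one triangle form a 3-connected nonplanar graph of minimum degree 5 with no $TK_5$.

Our second result has no connectivity assumption. It extends to all graphs without $TK_5$ a property of planar graphs that goes back to Lebesgue \cite{Le40}.

\begin{theo}\label{local}
Let $G$ be a graph of minimum degree at least $5$ containing no $TK_5$. Then $G$ has a vertex $w$ of degree $5$ whose five neighbors occur consecutively on a cycle of length at most $7$ in $G-w$.
\end{theo}

The snub dodecahedron shows that 7 is best possible. The vertex $w$ and three consecutive neighbors span a $K_4^-$. This proves the following conjecture of Mader \cite{Ma98} (see the concluding section of \cite{HWY4}).

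\begin{coro}\label{mader}
Every graph of minimum degree at least $5$ contains $K_4^-$ or $TK_5$.
\end{coro}

Corollary~\ref{mader} and the theorem of Ma and Yu (Lemma~\ref{MaYu} below) immediately imply the Kelmans-Seymour theorem. Also, a counterexample to Haj\'os' conjecture with fewest vertices is 4-connected \cite{YZ06}, and is nonplanar by the Four Color Theorem. So Theorem~\ref{main} gives the following. Haj\'os' conjecture itself is not settled here.

\begin{coro}
If some graph with no $TK_5$ is not $4$-colorable, then every such graph with fewest vertices has a vertex of degree $4$.
\end{coro}

We now outline the proof. We move vertices one at a time from a set $F$ to its connected complement $B$, and when $F$ has vertices of degree at most 3 we move only these. This rule keeps $B$ well connected: any three such vertices, and any fourth vertex with a neighbor in $B$, are the ends of four independent paths from one vertex of $B$. We stop just before $G/B$ loses its last $K_5$ minor. Unless $F$ contains one of two planar configurations, $F$ is then a subdivision of a 3-connected graph with a cycle all of whose vertices have degree at most 3. This cycle yields a $TK_5$.

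Growing a connected set as far as possible is an idea of Mader, and is also the starting point of \cite{HWY1} and \cite{G26}. Our rule for moving vertices was suggested by Mader's method of ordered cliques \cite{Ma73} and its use by Diwan \cite{Di22}. The use of discharging to find $K_4^-$, and the completion of a wheel by two crossing paths, follow \cite{MY10,HWY1}.

In Section 2, we use discharging to show that dense sets give $K_5$ minors or configurations. Section 3 contains the main argument. We prove Theorem~\ref{local} in Section 4 and Theorem~\ref{main} in Section 5.

We close this section with some notation. We write $[n]=\{1,\ldots,n\}$, and identify a set $F\subseteq V(G)$ with the subgraph it induces. Thus $d_F(v)$ is the degree of $v$ in $G[F]$. The neighbors of $F$ are the vertices outside $F$ adjacent to some vertex of $F$; they form the set $N(F)$. Paths are {\it independent} if none contains an internal vertex of another. A {\it $k$-fan} from $u$ to a set $A$ consists of $k$ independent paths from $u$ to distinct vertices of $A$, with no internal vertex in $A$.

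\section{Discharging and $K_5$ minors}

Let $G$ be a graph and $\emptyset\ne F\subseteq V(G)$. A vertex of $F$ is {\it marked} (in $F$) if it has a neighbor outside $F$. Let $F^+$ be obtained from $G[F]$ by adding a vertex $z$ adjacent to all marked vertices. If $F'\subseteq F$ and every component of $F-F'$ contains a vertex marked in $F$, then $(F')^+$ is a minor of $F^+$.

We say that $F$ is {\it solid} if every unmarked vertex has degree at least 5 and every nonempty set of unmarked vertices has at least four neighbors. Nonempty subsets of solid sets are solid. If $F$ is solid and $|P|\le 3$, then every component of $F-P$ contains a marked vertex. Put
$$\df(F)=\sum_{v\in F}\max\{0,\,4-d_F(v)\},$$
and call $F$ {\it dense} if $|F|\ge 2$ and $\df(F)\le 5$. A dense set has at least four vertices.

A {\it configuration} in $F$ is one of the following.
\begin{itemize}
\item[(C1)] An unmarked vertex $w$ of degree 5 whose neighbors form a path $c_1c_2c_3c_4c_5$, such that either $c_1c_5\in E(G)$, or $c_1$ and $c_5$ have an unmarked common neighbor $p\notin N(w)\cup\{w\}$.
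\item[(C2)] A cycle $v_1v_2v_3v_4v_5v_1$ of unmarked vertices and a path $r_1\ldots r_9$ disjoint from it, such that $v_5r_1,v_5r_9\in E(G)$ and
$N(v_i)=\{v_{i-1},v_{i+1},r_{2i-1},r_{2i},r_{2i+1}\}$ for $i\in[4]$, where $v_0=v_5$.
\end{itemize}
A configuration in a subset of $F$ is also a configuration in $F$.

\begin{lem}\label{discharge}
Let $F$ be a solid set with no configuration, and let $\Delta$ be a $2$-connected plane graph with $V(\Delta)\subseteq F$ and outer cycle $C$. Suppose $\nu$ edges of $C$ are declared virtual, and all other edges of $\Delta$ are edges of $G$. Suppose also that each vertex of $\Delta-C$ is unmarked and has the same incident edges in $\Delta$ as in $G$. Then
$$\nu+\sum_{v\in V(C)}(4-d_\Delta(v))\ge 6.$$
\end{lem}

\pf Call the vertices of $\Delta-C$ {\it inner}. Since $F$ is solid,
\begin{itemize}
\item[$(*)$] a simple closed curve formed by edges of $\Delta$ and arcs through bounded faces encloses no vertex if it passes through at most three vertices.
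\end{itemize}
Euler's formula gives
$$\sum_{v\in V(C)}(4-d_\Delta(v))+\sum_{v\ {\rm inner}}(6-d_\Delta(v))=6+\sum_f 2(|f|-3),$$
where $f$ ranges over the bounded faces and $|f|$ is the length of $f$. Give $f$ a charge equal to $2(|f|-3)$ plus the number of virtual edges on $f$. Inner vertices have degree at least 5, so it suffices to show that the faces can send charge 1 to each inner vertex of degree 5.

Call $f$ {\it large} if $|f|\ge4$ or $f$ is incident with a virtual edge. As (C1) does not occur, each inner vertex of degree 5 is on a large face. Call it {\it tight} if it is on only one. Each large face sends 1 to each of its tight vertices, and $1/2$ to each of its other inner vertices of degree 5. We check that $f$ has enough charge.

If $f$ has a virtual edge, then it has at most $|f|-2$ inner vertices and charge at least $2|f|-5\ge |f|-2$. If $|f|\ge 6$, its charge is at least $|f|$. So assume that $f$ has no virtual edge and $|f|\in\{4,5\}$.

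Suppose $|f|=4$, and let $w,p$ be opposite vertices of $f$. If both are inner, then they are nonadjacent by $(*)$, and neither is tight since (C1) does not occur. So $f$ sends at most 1 to each pair of opposite vertices, and at most 2 in total.

Suppose $|f|=5$. Its charge 4 is enough unless $f$ is bounded by a cycle $v_1\ldots v_5v_1$ of inner vertices with $v_1,\ldots,v_4$ tight. The triangles at $v_1,\ldots,v_4$ then give a walk $r_1\ldots r_9$ with the adjacencies in (C2). By $(*)$ the 5-cycle has no chord, so no $r_j$ is on it. Suppose $r_j=r_k$ with $j<k$, and put $i=\lceil j/2\rceil$ and $l=\lfloor k/2\rfloor$. The neighbors of $v_i$ are distinct, so $i<l$. The path $v_ir_jv_l$ and an arc through $f$ form a closed curve separating $r_{j+1}$ from $v_5$, contrary to $(*)$. Hence (C2) occurs, a contradiction. \qed

\medskip

We need the following form of Wagner's theorem \cite{Wa37}, given by K\'ezdy and McGuinness \cite{KM92}. Here $V_8$ is the cubic graph consisting of an 8-cycle and its four long diagonals.

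\begin{lem}\label{wagner}
Let $J\not\cong V_8$ be a $3$-connected graph with no $K_5$ minor. For every $TK_{3,3}$ in $J$, the two classes of branch vertices can be named $A,A'$ so that the vertices of $A'$ lie in three different components of $J-A$.
\end{lem}

\begin{lem}\label{flat}
Let $F$ be solid and $2$-connected, and suppose $F^+$ has no $K_5$ minor.
\begin{itemize}
\item[$(i)$] If no $2$-cut of $F$ leaves three or more components, then $F$ has a plane drawing with all marked vertices on the outer cycle.
\item[$(ii)$] Let $\Theta\subseteq F$ be the union of three independent paths from $s$ to $s'$, with internal vertices $m_1,m_2,m_3$, respectively. Suppose $F$ has three disjoint (possibly trivial) paths from $m_1,m_2,m_3$ to marked vertices, otherwise disjoint from $\Theta$. Then $m_1,m_2,m_3$ lie in different components of $F-\{s,s'\}$.
\end{itemize}
\end{lem}

\pf Since $F$ is solid, every cut of $F^+$ of size at most 3 contains $z$. So $F^+$ is 3-connected. Nonneighbors of $z$ have degree at least 5, so $F^+\not\cong V_8$. Thus Lemma~\ref{wagner} applies to $F^+$, and its class $A$ always contains $z$. This gives $(ii)$. Under the hypothesis of $(i)$ it shows that $F^+$ has no $TK_{3,3}$, so $F^+$ is planar by Kuratowski's theorem. \qed

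\begin{lem}\label{dense}
Let $F$ be a solid set with no configuration. If $F$ has a dense subset, then $F^+$ has a $K_5$ minor.
\end{lem}

\pf Let $F$ be a minimal counterexample. If a dense subset misses a marked vertex $v$, then $F-v$ is a smaller counterexample. So every dense subset contains all marked vertices. Since unmarked vertices have degree at least 5, $F$ itself is dense.

Suppose that $|P|\le 1$ and $F-P$ is disconnected, or that $|P|=2$ and $F-P$ has at least three components. Choose a component $K$ of $F-P$ whose contribution $\delta$ to $\df(F)$ is least. Then $\delta\le 2$ if $|P|\le1$, and $\delta\le1$ if $|P|=2$. A single vertex would contribute at least $4-|P|>\delta$, so $|K|\ge2$. Let $F'$ consist of $K$ and those vertices of $P$ with at least two neighbors in $K$. Then $\df(F')\le\delta+2|P|\le5$. But $F'$ misses the marked vertices in the other components of $F-P$, a contradiction.

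Hence Lemma~\ref{flat}$(i)$ applies to $F$. Lemma~\ref{discharge}, with $\Delta=F$ and $\nu=0$, now gives $\df(F)\ge6$, a contradiction. \qed

\section{Admissible sets}

For a solid set $F$, let $D(F)=\{v\in F: d_F(v)\le3\}$ and $B=G-F$. Note that every vertex of degree at most 4 in $F$ is marked. We call $F$ {\it admissible} if the following hold.
\begin{itemize}
\item[(A1)] $B$ is connected.
\item[(A2)] For each $c\in V(B)$, any two vertices of $D(F)$ have neighbors in a common component of $B-c$.
\item[(A3)] If $p_1,p_2,p_3,p_4$ are distinct marked vertices, at least three of which are in $D(F)$, then there is a 4-fan from some vertex of $B$ to $\{p_1,p_2,p_3,p_4\}$ with all internal vertices in $B$.
\end{itemize}

\begin{lem}\label{peel}
Let $F$ be admissible with $|F|\ge2$, and let $v$ be a marked vertex. If $v\in D(F)$ or $D(F)=\emptyset$, then $F-v$ is admissible.
\end{lem}

\pf Clearly (A1) holds for $F-v$. Each vertex of $D(F-v)$ has a neighbor in $B$, and is in $D(F)$ or adjacent to $v$.

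We check (A2) for $u,u'\in D(F-v)$. For $c=v$ it follows from (A1), so let $c\in V(B)$. There is nothing to prove if $u,u'$ are both in $D(F)$ or both adjacent to $v$. So let $u\in D(F)$ and $u'v\in E(G)$. Then $v\in D(F)$, so $u$ and $v$ have neighbors in a common component of $B-c$. This gives (A2).

Now let $p_1,\ldots,p_4$ be as in (A3) for $F-v$, and let $k$ be the number of them adjacent to $v$. Those not adjacent to $v$ are marked in $F$, and belong to $D(F)$ if they belong to $D(F-v)$. If $k\ge3$, then by (A1) there is a fan from $v$. So assume $k\le2$. Then some $p_i$ not adjacent to $v$ is in $D(F)$, and hence $v\in D(F)$. If $k=0$, we apply (A3) for $F$. If $k=1$, we apply it with $v$ in place of the $p_i$ adjacent to $v$, and extend one path by the edge $vp_i$.

Finally let $k=2$, say $p_1,p_2$ are not adjacent to $v$ and $p_1\in D(F)$. In $G[V(B)\cup\{v,p_1,p_2\}]$, no vertex of $B$ separates $v$ from $p_1$, by (A2). Neither of $p_1,p_2$ separates $v$ from the other, by (A1). So this graph has a 2-fan from $v$ to $\{p_1,p_2\}$, by Menger's theorem. Add the edges $vp_3$ and $vp_4$. \qed

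\medskip

We use two more known results. The first is a special case of a theorem of Perfect \cite{Pe68}. The second is the two paths theorem \cite{Se80}, in the form given in \cite{RS90}.

\begin{lem}\label{perfect}
If a graph has a $k$-fan from $u$ to $A$, and a path from $u$ to $a\in A$ with no internal vertex in $A$, then it has a $k$-fan from $u$ to $A$ in which one path ends at $a$.
\end{lem}

\begin{lem}\label{2paths}
Let $H$ be a graph and let $A\subseteq V(H)$ be cyclically ordered. Suppose every nonempty subset of $V(H)-A$ has at least four neighbors. Then either $H$ can be drawn in a closed disc without crossings, with $A$ on the boundary in the given order, or there are $a_1,a_2,a_3,a_4\in A$ in this order and disjoint paths from $a_1$ to $a_3$ and from $a_2$ to $a_4$ with no internal vertex in $A$.
\end{lem}

\begin{theo}\label{core}
Let $G$ be a graph containing no $TK_5$, and let $F\subseteq V(G)$ be an admissible set with a dense subset. Then $F$ contains a configuration.
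\end{theo}

\pf Suppose not. By Lemma~\ref{dense}, $F^+$ has a $K_5$ minor. Passing to a subset, we may assume that $F$ is a minimal admissible set such that $F^+$ has a $K_5$ minor. Write $D=D(F)$. Then
\begin{itemize}
\item[(1)] $D\ne\emptyset$, and $(F-u)^+$ has no $K_5$ minor for any $u\in D$.
\end{itemize}
The second assertion follows from Lemma~\ref{peel}. Suppose $D=\emptyset$. Choose a marked vertex $v$, with $d_F(v)=4$ if $F$ has a vertex of degree 4. Then $\df(F-v)\le4$, so Lemmas~\ref{dense} and \ref{peel} contradict the minimality of $F$.

\begin{itemize}
\item[(2)] Every dense subset of $F$ contains $D$, and $\df(F)\ge4$.
\end{itemize}
The first assertion follows from (1) and Lemma~\ref{dense}. The second follows from the first, since $\df(F-u)\le\df(F)+2$ for $u\in D$.

\begin{itemize}
\item[(3)] $F$ is 2-connected.
\end{itemize}
Otherwise, let $P$ be a minimal set with $F-P$ disconnected, so $|P|\le1$. As $P\cup\{z\}$ is a cut of $F^+$, some component $K$ of $F-P$ is such that $(K\cup P)^+$ has a $K_5$ minor. This graph is a minor of $(F-u)^+$ for any $u\in D-(K\cup P)$. So $D\subseteq K\cup P$ by (1). If $K'$ is another component of $F-P$, then $K'\cup P$ is dense. Hence $D\subseteq P$ by (2), and $\df(F)\le3$, contrary to (2).

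\begin{itemize}
\item[(4)] $F$ is a subdivision of a 3-connected graph $R$.
\end{itemize}
Let $\{p,q\}$ be a 2-cut of $F$. Since $\{p,q,z\}$ is a 3-cut of $F^+$, there is a component $K$ of $F-\{p,q\}$ such that $F^+[K\cup\{p,q,z\}]$ has a $K_5$ minor once $\{p,q,z\}$ is made into a triangle. By (3), the blocks of $F-K$ form a chain from $p$ to $q$. Suppose some block $Z$ has at least three vertices, and let $p',q'$ be the vertices at which the chain enters and leaves $Z$.

Suppose $Z-\{p',q'\}$ contains some $u\in D$. Using a 2-fan in $Z$ from $u$ to $\{p',q'\}$, we can partition the connected graph $Z-u$ into two adjacent connected sets, containing $p'$ and $q'$, respectively, and each containing a neighbor of $u$. So in $(F-u)^+$ the triangle on $\{p,q,z\}$ can be produced by contractions outside $K$, contrary to (1). Thus $D\cap Z\subseteq\{p',q'\}$, and $Z$ is dense. By (2), $D\subseteq\{p',q'\}$. Both vertices have degree at least 3 in $F$, so $\df(F)\le2$, contrary to (2).

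Hence, for every 2-cut $\{p,q\}$, deleting some component of $F-\{p,q\}$ from $F$ leaves a path from $p$ to $q$. Since $F$ has a $K_4$ minor, (4) follows.

\medskip

The paths of $F$ corresponding to edges of $R$ are called {\it segments}. An edge of $R$ is {\it long} if its segment has internal vertices; these are in $D$ and so are marked. An {\it element} is a long edge of $R$ or a vertex of degree 3 in $R$. By (1), elements exist. For an element $x$, let $F_x$ be the subdivision of $R-x$ contained in $F$. It is a 2-connected induced subgraph, and all vertices of $F-F_x$ are in $D$. So $F_x^+$ has no $K_5$ minor, by (1). The main step is the following.
\begin{itemize}
\item[(5)] For every element $x$, the graph $R-x$ has at least two vertices of degree 2.
\end{itemize}
Suppose (5) fails for $x$. We will find an element $y$ such that $F_y^+$ has a $K_5$ minor. Call the neighbors of $x$ in $R$ (or the ends of $x$, if $x$ is an edge) the {\it sites}. They are marked in $F_x$. As $R$ is 3-connected, every component left by a 2-cut of $R-x$ contains a site.

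We define a 3-connected graph $R'$. If $R-x$ is 3-connected, let $R'=R-x$. Otherwise $R-x$ has a 2-cut. In each of two components left by this cut, choose a minimal nonempty set with exactly two neighbors in $R-x$. One of these sets, say $Y$, has at least two vertices, as (5) fails. Let $a,b$ be its neighbors, and let $R'=(R-x)[Y\cup\{a,b\}]+ab$. This graph is 3-connected by the minimality of $Y$. Note that $Y$ contains one or two sites, and that some site is outside $R'$. We treat $ab$ as a new edge with no segment.

Let $\Delta_0$ be the union of the segments of the edges of $R'$. A {\it frame} is a subdivision of $R'$ in $F_x$ containing $\Delta_0$. Thus a frame is $F_x$ itself if $R'=R-x$, and is $\Delta_0$ together with an $a$-$b$ path otherwise. Deleting two vertices from a frame leaves at most two components.

Call $x$ {\it simple} if no 2-cut of $F_x$ leaves three or more components. This is the case when $R'=R-x$.
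\begin{itemize}
\item[(5a)] $R'$ has a plane drawing whose outer cycle contains all vertices of $R'$ marked in $F_x$, all long edges of $R'$, and $ab$ (if defined).
\end{itemize}
If $x$ is simple, draw $F_x$ as in Lemma~\ref{flat}$(i)$, with outer cycle $C$. If $ab$ is defined, then $F_x-\{a,b\}$ has exactly two components, and each contains a site, which lies on $C$. So in either case $\Delta_0\cup C$ is a frame with outer cycle $C$. We use the resulting drawing of $R'$.

If $x$ is not simple, choose a minimal 2-connected set $F'\subseteq F_x$ that properly contains $V(\Delta_0)$ and is such that $(F')^+$ has no $K_5$ minor. Choose a frame in $F'$ whose $a$-$b$ path runs through a component $K_0$ of $F'-V(\Delta_0)$. If a 2-cut of $F'$ left three or more components, one of them would miss this frame and could be deleted, contrary to minimality. So $F'$ can be drawn as in Lemma~\ref{flat}$(i)$. Since $K_0$ contains a vertex marked in $F'$, the $a$-$b$ path lies on the outer cycle of the frame. This proves (5a).

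\medskip

Apply Lemma~\ref{discharge} to $R'$ and the solid set $F_x$, declaring $ab$ and the long edges virtual. The sites in $Y$, the vertices $a,b$ and the edge $ab$ contribute at most 5 to the left side of the inequality. (If $R'=R-x$, the sites contribute at most 3.) Hence
\begin{itemize}
\item[(5b)] the outer cycle of $R'$ contains an element $y$ that is either a long edge, or a vertex of degree 3 in $R$ different from $a$, $b$ and the sites.
\end{itemize}
Draw every frame according to (5a). We claim that
\begin{itemize}
\item[(5c)] there are a frame $\Delta$, with outer cycle $C$, and a path $\Pi$ in $F$ through $x$ (or containing the segment of $x$) that meets $\Delta$ only in its ends $s,s'\in V(C)$, with these properties:
\begin{itemize}
\item $s,s'$ are not internal vertices of segments in $\Delta_0$, and $C-\{s,s'\}$ has two components $A_1,A_2$;
\item $A_1$ contains $y$ (or the interior of its segment), and $A_2$ contains a vertex of $R'$;
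\item some path $L$ in $F$ joins a vertex $m_2$ of $A_2$ to a vertex marked in $F$, and meets $\Delta\cup\Pi$ only in $m_2$.
\end{itemize}
\end{itemize}

{\it Case} 1. $x$ is simple.

Let $\Delta=\Delta_0\cup C$ as above. All sites lie on $C$. Let $s,s'$ be consecutive sites on $C$ such that the open arc $A_1$ between them contains $y$ and no site. Let $\Pi$ be the $s$-$s'$ path whose interior is in $F-F_x$.

We check that the other open arc $A_2$ contains a vertex of $R'$. If $R'=R-x$, then either $A_2$ contains a third site, or $x$ is an edge and $s,s'$ are nonadjacent in $R'$. Otherwise both $a$-$b$ paths in $C$ have a site in their interiors, so $a$ or $b$ is in $A_2$.

Suppose that no vertex of $A_2$ is marked in $F$ and no long edge joins $x$ to a site in $A_2$. Draw $x$ and its segments outside $C$. Then all marked vertices of $F$ lie on the face bounded by $\Pi$ and $A_1$. So $F^+$ is planar, a contradiction. Hence $L$ exists, and may be chosen to be trivial or to lie in the segment from $x$ to a third site.

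\medskip

{\it Case} 2. $x$ is not simple.

Let $F_x-\{p,q\}$ have at least three components. Then $p$ and $q$ have degree at least 3, so they are vertices of $R$. Neither is in $Y$: otherwise a frame would contain all its neighbors in $F_x$, except possibly the other one of $p,q$, and so $F_x-\{p,q\}$ would have at most two components. Hence $\Delta_0-\{a,b\}$ lies in a component $K_1$ of $F_x-\{p,q\}$. At most one component is the interior of a segment. So some component $K_2\ne K_1$ contains a site. Let $K_3$ be a third component.

A cycle of $F_x$ meeting $Y$ and $K_2$ contains an $a$-$b$ path $A^*$ that passes through $p$, $K_2$ and $q$, avoids $K_3$, and is internally disjoint from $\Delta_0$. Let $\Delta=\Delta_0\cup A^*$. Let $\Pi$ run from a site $s\in Y$ through $x$ to a site in $K_2$, and then within $K_2$ until it first meets $A^*$, at $s'$. Each component of $C-\{s,s'\}$ contains one of $a,b$ and one of $p,q$. Let $A_1$ be the one containing $y$, and let $m_2$ be the vertex of $\{p,q\}$ in $A_2$.

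The component of $F-\{p,q,x\}$ containing $K_3$ (of $F-\{p,q\}$, if $x$ is an edge) avoids $\Delta\cup\Pi$, is adjacent to $m_2$, and contains a marked vertex. This gives $L$, and proves (5c).

\medskip

Now $\Pi$ and $L$ are contained in $F_y$. The graph $\Delta\cap F_y$ is a subdivision of the 2-connected graph $R'-y$. Its outer cycle consists of $s$, $s'$, $A_2$ and an open arc $A_1'$.

Suppose first that $y$ is a long edge with ends $s,s'$. Then we are in Case 1, $x$ is a vertex, and the third site $s''$ is in $A_2$. The following five sets form a $K_5$ minor in $F_y^+$: the set $\{z\}$; the interior of $\Pi$; the set $A_1'\cup\{s\}$; the set $\{s'\}$; and $A_2$ together with the interior of the segment from $x$ to $s''$. Indeed, $s,s',x$ are marked in $F_y$, and the last set contains $L$. This is a contradiction.

Otherwise $A_1'$ contains a vertex $m_1$ of $R'$ that is marked in $F_y$. If $y$ is an edge, take an end of $y$ other than $s,s'$. If $y$ is a vertex, take its neighbor off the outer cycle of $R'$. Facial cycles of 3-connected plane graphs are induced and nonseparating. So the inner vertices of $R'$ induce a connected graph, in which every outer vertex has a neighbor. Since $A_2$ contains a vertex of $R'$, it follows that $m_1$ and $m_2$ lie in the same component of $F_y-\{s,s'\}$. The path $\Pi$ has a marked internal vertex $m_3$. So $\Pi$ and the $s$-$s'$ paths along $A_1'$ and $A_2$ contradict Lemma~\ref{flat}$(ii)$ for $F_y$. This proves (5).

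\medskip

By (5), both ends of a long edge have degree 3 in $R$, and every vertex of degree 3 in $R$ has two neighbors of degree 3. So $R$ has an induced cycle all of whose vertices have degree 3. Let $Q$ be the corresponding cycle of $F$. Then $V(Q)\subseteq D$, and every component of $F-Q$ has at least three neighbors on $Q$.

Suppose all marked vertices lie on $Q$. Since $F^+$ is not planar, Lemma~\ref{2paths} gives two disjoint paths in $F$ whose ends alternate on $Q$, and which are otherwise disjoint from $Q$. With $Q$ they form a $TK_4$ whose branch vertices are in $D$. By (A3), $G$ contains $TK_5$, a contradiction.

So some component $K$ of $F-Q$ contains a marked vertex. Choose $u\in K$ with a 3-fan to $V(Q)$. We claim that $F^+$ has a 4-fan from $u$ to $V(Q)\cup\{z\}$. Otherwise some set $P$ of at most three vertices other than $u$ meets all paths from $u$ to $V(Q)\cup\{z\}$. The 3-fan forces $z\notin P$, so the component of $F-P$ containing $u$ has no marked vertex. This is impossible as $F$ is solid.

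By Lemma~\ref{perfect}, we may choose the 4-fan so that its ends are $z$ and three vertices $p_1,p_2,p_3$ of $Q$. Let $p_4$ be the vertex preceding $z$ on its path. The cycle $Q$, the fan with $z$ deleted, and the fan to $\{p_1,p_2,p_3,p_4\}$ given by (A3) form a $TK_5$ in $G$. This is the final contradiction. \qed

\section{Separations of order at most 3}

{\sl Proof of Theorem~\ref{local}}. We may assume that $G$ is connected. It suffices to find a configuration whose unmarked vertices have the same degree as in $G$; in (C2) we take $w=v_1$. If $G$ is 4-connected, then for any vertex $s$ the set $F=V(G)-\{s\}$ is solid and $D(F)=\emptyset$. So $F$ is admissible and dense, and Theorem~\ref{core} applies.

Otherwise, choose a set $S$ with $|S|\le3$ and distinct components $X,O$ of $G-S$ with $N(X)=N(O)=S$, such that $X$ is minimal. Then
\begin{itemize}
\item[(1)] if $\emptyset\ne Y\subseteq X$ and $Y\cup N(Y)\ne X\cup S$, then $|N(Y)|\ge4$.
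\end{itemize}
Suppose $Y$ is a counterexample; we may assume it is connected. Let $O'$ be the component of $G-N(Y)$ containing $O$, and let $X'$ be the component of $G-N(O')$ containing $Y$. Then $N(X')=N(O')\subseteq N(Y)$ and $X'\subseteq X$. By minimality $X'=X$, so $S\subseteq N(Y)$. Hence some component $Y'\ne Y$ of $G-N(Y)$ is contained in $X$. Now $Y'$ and the component of $G-N(Y')$ containing $Y$ both have neighborhood $N(Y')$, contrary to the minimality of $X$.

\medskip

We now work in $G[X\cup S\cup O]$. Let $S_0$ be the set of vertices of $S$ with at most three neighbors in $X$. If there are none, let $S_0$ consist of one arbitrary vertex of $S$. Put $F=(X\cup S)-S_0$, so that $V(B)=O\cup S_0$. The unmarked vertices of $F$ are in $X$, so $F$ is solid by (1). Each vertex of $D(F)$ is in $X$ and has at least two neighbors in $S_0$.
\begin{itemize}
\item[(2)] $F$ is admissible.
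\end{itemize}
Clearly (A1) holds. Two vertices of $D(F)$ have a common neighbor $s\in S_0$, and both have neighbors in the connected graph $B-s$. This gives (A2). For (A3), it suffices by (A1) to find a vertex of $S_0$ adjacent to three of $p_1,\ldots,p_4$. If $|S_0|=2$, either vertex of $S_0$ will do. If $|S_0|=3$, there are at least seven edges between $\{p_1,\ldots,p_4\}$ and $S_0$, so such a vertex exists.

\begin{itemize}
\item[(3)] $F$ is dense.
\end{itemize}
Vertices of $S-S_0$ contribute nothing to $\df(F)$, and a vertex of $X$ with $t\ge1$ neighbors in $S_0$ contributes at most $t-1$. So $\df(F)\le3$ if $|S_0|\le2$. If $|S_0|=3$, then $\df(F)\le9-n$, where $n$ is the number of vertices of $X$ with a neighbor in $S$. Suppose $n\le3$. By (1), $X$ has no other vertices. So $X$ is a triangle, and each of its vertices is adjacent to all of $S$. Then $X$, two vertices of $S$, and a path joining these two through $O$ form a $TK_5$. Hence $n\ge4$, and (3) holds.

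\medskip

By Theorem~\ref{core}, $F$ contains a configuration. Its unmarked vertices are in $X$, so they have the same degree as in $G$. \qed

\section{4-Separations and wheels}

We need the theorem of Ma and Yu \cite{MY13}, and a consequence of the theorem of Watkins and Mesner \cite{WM67}.

\begin{lem}\label{MaYu}
Every $5$-connected nonplanar graph containing $K_4^-$ contains $TK_5$.
\end{lem}

\begin{lem}\label{WM}
If three vertices $t_1,t_2,t_3$ of a $2$-connected graph lie on no common cycle, then there are disjoint vertex sets $D_1,D_2,D_3$ with $t_i\in D_i$ and $|N(D_i)|\le2$ for $i\in[3]$.
\end{lem}

Let $T$ be a set of four vertices. A {\it $T$-wheel} consists of a vertex $w\notin T$ (the {\it center}), a cycle avoiding $w$ (the {\it rim}), and a 4-fan from $w$ to $T$ each of whose paths meets the rim in exactly one vertex. The rim determines a cyclic order of $T$.

\begin{lem}\label{wheel}
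Let $G$ be a $4$-connected graph of minimum degree at least $5$ containing no $TK_5$. Let $X\subseteq V(G)$ be nonempty and let $T=N(X)$, where $|T|=4$ and $X\cup T\ne V(G)$. Then $G[X\cup T]$ contains a $T$-wheel.
\end{lem}

\pf Suppose a nonempty proper subset $X'$ of $X$ has four neighbors. By Menger's theorem there are four disjoint paths from $N(X')$ to $T$. They lie in $(X\cup T)-X'$, so they extend an $N(X')$-wheel in $G[X'\cup N(X')]$ to a $T$-wheel. By induction we may therefore assume that
\begin{itemize}
\item[(1)] every nonempty proper subset of $X$ has at least five neighbors.
\end{itemize}
Since $|X|\ge2$, it follows that each vertex of $T$ has at least two neighbors in $X$. Let $T=\{t_1,t_2,t_3,t_4\}$, where $t_1$ has the fewest neighbors in $X$, and put $F=(X\cup T)-\{t_1\}$. Each component of $G-(X\cup T)$ is adjacent to all of $T$. So the unmarked vertices of $F$ are in $X$, $F$ is solid, and $B=G-F$ is connected. Also $D(F)\subseteq\{t_2,t_3,t_4\}$.
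\begin{itemize}
\item[(2)] $F$ is admissible.
\end{itemize}
For $c=t_1$, (A2) is clear. Let $c\in V(B)-\{t_1\}$. Each component of $B-\{c,t_1\}$ has at least three neighbors in $T$. If one of them is not adjacent to $t_1$, it is adjacent to all of $D(F)$. Otherwise $B-c$ is connected, and each vertex of $D(F)$ has a neighbor in it, having at least two neighbors in $B$. So (A2) holds. In (A3) the four vertices are $t_2,t_3,t_4$ and a neighbor $p$ of $t_1$ in $X$. Take a 4-fan to $T$ from a vertex outside $X\cup T$, and add the edge $t_1p$.

\begin{itemize}
\item[(3)] $F$ has a dense subset.
\end{itemize}
We have $\df(F)\le5$ unless $t_2,t_3,t_4$, and hence also $t_1$, each have exactly two neighbors in $X$. In that case $\df(X)\le8-n$, where $n$ is the number of vertices of $X$ with a neighbor in $T$. So we may assume $n=2$. Since $G$ is 4-connected, $X$ then consists of two adjacent vertices, both adjacent to all of $T$.

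The graph $G-X$ is 2-connected. A cycle of $G-X$ through $t_1,t_2,t_3$ would give a $TK_5$. So let $D_1,D_2,D_3$ be given by Lemma~\ref{WM} for $G-X$, and choose $i$ with $t_4\notin D_i$. The set $D_i-\{t_i\}$ has at most three neighbors in $G$, none of them in $X$, so it is empty. Then $t_i$ has degree at most 4 in $G$, a contradiction. This proves (3).

\medskip

By Theorem~\ref{core}, $F$ contains a configuration. In case (C1), let $Z=\{w\}$, $A=\{c_1,\ldots,c_5\}$ and $U=\{p\}$, with $U=\emptyset$ if $c_1c_5\in E(G)$. In case (C2), let $Z=\{v_1,\ldots,v_4\}$, $A=\{r_1,\ldots,r_9\}$ and $U=\{v_5\}$. In both cases $Z\cup U\subseteq X$ and $N(Z)\subseteq A\cup U$.
\begin{itemize}
\item[(4)] $G-(Z\cup U)$ has four disjoint paths from $T$ to $A$, each meeting $A$ only at its end.
\end{itemize}
Otherwise some set $P$ of at most three vertices meets all such paths. The component of $G-(P\cup U)$ containing $Z$ then misses $T$, so it is a subset of $X-U$ with at most $3+|U|$ neighbors. This contradicts (1) or the 4-connectivity of $G$.

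\medskip

The paths in (4) use all of $T$, so they lie in $G[X\cup T]$. In case (C1) they give a $T$-wheel with center $w$ and rim on $A\cup U$. In case (C2), let their ends be $r_{j_1},\ldots,r_{j_4}$ with $j_1<j_2<j_3<j_4$. By the symmetry exchanging $r_j$ with $r_{10-j}$, we may assume that $j_2\le3$, or that $j_2=4$ and $j_3\le6$.

If $j_2\le3$, take center $v_1$ and rim $v_5r_1r_2r_3v_2v_3v_4v_5$. Extend the fourth path along $r_{j_4}\ldots r_9$ to $v_5$. If $j_3\ge4$, extend the third path along $r_{j_3}\ldots r_4$ to $v_2$.

If $j_2=4$ and $j_3\le6$, take center $v_2$ and rim $v_1r_3r_4r_5v_3v_4v_5v_1$. If $j_1\le2$, extend the first path by $r_{j_1}v_1$. If $j_3=6$, extend the third path by $r_6r_5$. Extend the fourth path by $r_6v_3$ if $j_4=6$, and along $r_{j_4}\ldots r_7$ to $v_3$ otherwise.

In both cases the four paths remain disjoint, and each meets the rim only in its end, which is adjacent to the center. So we have a $T$-wheel. \qed

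\medskip

{\sl Proof of Theorem~\ref{main}}. Suppose $G$ is 4-connected and nonplanar, has minimum degree at least 5, and contains no $TK_5$. By Corollary~\ref{mader} and Lemma~\ref{MaYu}, $G$ is not 5-connected. So $G=G_1\cup G_2$ for induced subgraphs $G_1,G_2$ that meet in a 4-cut $T$, each having a vertex outside $T$. By Lemma~\ref{wheel}, $G_i$ contains a $T$-wheel $W_i$ for $i\in[2]$. Let $t_1,t_2,t_3,t_4$ be the cyclic order of $T$ determined by $W_1$.

Disjoint paths in $G_2$ from $t_1$ to $t_3$ and from $t_2$ to $t_4$ would form a $TK_5$ with $W_1$. So there are no such paths. By Lemma~\ref{2paths}, $G_2$ can be drawn in a disc with $t_1,t_2,t_3,t_4$ on the boundary in this order. Moreover, $W_2$ determines the same cyclic order, up to reversal, since otherwise it would contain two such paths. By symmetry, $G_1$ also has such a drawing. Gluing the two discs shows that $G$ is planar, a contradiction. \qed

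\begin{thebibliography}{99}

\bibitem{Di22} A. A. Diwan, Subdivisions of maximal 3-degenerate graphs of order $d+1$ in graphs of minimum degree $d$, {\it J. Graph Theory} (2022).

\bibitem{G26} A. Gir\~ao, F. Illingworth, B. Mohar, S. Norin, R. Steiner, Y. Tamitegama, J. Tan, D. R. Wood and J. H. Yip, The dominating 4-colour theorem, arXiv:2605.10112.

\bibitem{HWY1} D. He, Y. Wang and X. Yu, The Kelmans-Seymour conjecture I: special separations, {\it J. Combin. Theory Ser. B} {\bf 144} (2020); arXiv:1511.05020.

\bibitem{HWY4} D. He, Y. Wang and X. Yu, The Kelmans-Seymour conjecture IV: a proof, {\it J. Combin. Theory Ser. B} {\bf 144} (2020) 309--358.

\bibitem{KMY15} K. Kawarabayashi, J. Ma and X. Yu, $K_5$-subdivisions in graphs containing $K_{2,3}$, {\it J. Combin. Theory Ser. B} {\bf 113} (2015) 18--67.

\bibitem{KM92} A. K\'ezdy and P. McGuinness, Sequential and parallel algorithms to find a $K_5$ minor, {\it Proc. Third ACM-SIAM Symposium on Discrete Algorithms} (1992) 345--356.

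\bibitem{Le40} H. Lebesgue, Quelques cons\'equences simples de la formule d'Euler, {\it J. Math. Pures Appl.} {\bf 19} (1940) 27--43.

\bibitem{MY10} J. Ma and X. Yu, Independent paths and $K_5$-subdivisions, {\it J. Combin. Theory Ser. B} {\bf 100} (2010) 600--616.

\bibitem{MY13} J. Ma and X. Yu, $K_5$-subdivisions in graphs containing $K_4^-$, {\it J. Combin. Theory Ser. B} {\bf 103} (2013) 713--732.

\bibitem{Ma73} W. Mader, Grad und lokaler Zusammenhang in endlichen Graphen, {\it Math. Ann.} {\bf 205} (1973) 9--11.

\bibitem{Ma98} W. Mader, $3n-5$ edges do force a subdivision of $K_5$, {\it Combinatorica} {\bf 18} (1998) 569--595.

\bibitem{Pe68} H. Perfect, Applications of Menger's graph theorem, {\it J. Math. Anal. Appl.} {\bf 22} (1968) 96--111.

\bibitem{RS90} N. Robertson and P. D. Seymour, Graph minors IX. Disjoint crossed paths, {\it J. Combin. Theory Ser. B} {\bf 49} (1990) 40--77.

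\bibitem{Se80} P. D. Seymour, Disjoint paths in graphs, {\it Discrete Math.} {\bf 29} (1980) 293--309.

\bibitem{Wa37} K. Wagner, \"Uber eine Eigenschaft der ebenen Komplexe, {\it Math. Ann.} {\bf 114} (1937) 570--590.

\bibitem{WM67} M. E. Watkins and D. M. Mesner, Cycles and connectivity in graphs, {\it Canad. J. Math.} {\bf 19} (1967) 1319--1328.

\bibitem{XXYY} Q. Xie, S. Xie, X. Yuan and X. Yu, 4-Separations in Haj\'os graphs, arXiv:2004.12468.

\bibitem{YZ06} X. Yu and F. Zickfeld, Reducing Haj\'os' 4-coloring conjecture to 4-connected graphs, {\it J. Combin. Theory Ser. B} {\bf 96} (2006) 482--492.

\end{thebibliography}

\end{document}
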